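\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}
\begin{document}
\title{Finite Time Blow Up for Incompressible Fluids: Random Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

An ideal fluid in the periodic box
${\mathbf T}^3=({\mathbf R}/2\pi{\mathbf Z})^3$ moves according to the Euler
equations
\begin{equation}
\partial_t u+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0. \label{e}
\end{equation}
We write $\omega=\nabla\times u$ for the vorticity, $X(a,t)$ for the path of
the particle with label $a$, and $A=X^{-1}$ for the back-to-labels map.
Constantin (\cite{c}) recast (\ref{e}) as a closed system for $A$ and solved
it for a short time in $C^{1,\mu}$. His paper ends with the suggestion that
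incompressible motion disperses large gradients of $A$, so that blow up might
be unstable or might not occur at all.

Blow up is now known to occur. It was proved for $C^{1,\mu}$ data
(\cite{el}, \cite{egm}), for smooth data in a cylinder (\cite{ch}), and
recently for smooth data without boundaries (\cite{oai}, \cite{zh},
\cite{abc}). There are also examples with bounded vorticity in critical Besov
spaces (\cite{y}). The initial velocities in these works are highly organized.
They have exact symmetries, or they consist of infinitely many layers whose
positions, orientations and amplitudes are tuned to each other. The stability
theorems in \cite{egm} and \cite{ch} hold inside symmetry classes, and every
smooth solution that blows up is linearly unstable (\cite{vv}).

The initial velocities of turbulence theory are not organized in this way. One
prescribes a spectrum and draws the Fourier coefficients independently, with
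random phases (\cite{bat}). In this paper we show that blow up can survive
such a choice. We construct a centered, translation invariant Gaussian velocity
field, with independent nondegenerate Fourier coefficients, for which the
Euler equations have a local classical solution almost surely and this
solution blows up with probability as close to one as we wish (Theorem 1). We
also give conditions on the energy and helicity of the individual modes that
force blow up for \emph{every} choice of the phases (Theorem 2). Both
conclusions persist when an arbitrary field from a prescribed ball of $H^7$ is
added to the data. To our knowledge, blow up with positive probability was not
known for any homogeneous Gaussian ensemble in which (\ref{e}) is locally well
posed.

The results have two limitations. The velocities are $C^1$ and their
vorticities have absolutely convergent Fourier series, but the proof gives no
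H\"older modulus for the vorticity. And the part of the spectrum that causes
the blow up is very lacunary. We do not prove that smooth random data blow up.

The idea is that the particle which becomes singular can be chosen after the
coefficients have been drawn. A displacement of the label by less than one
wavelength gives a very short wave any phase we like, and hardly changes what
the particle sees of the longer waves. This is the mechanism behind Sidon's
theorem on lacunary series (\cite{zyg}). We use it as a feedback control. The
spectrum contains weak waves in a fine net of directions. At each stage we
inspect the actual solution, determine which wave it amplifies, and move to a
particle at which this wave is present and the others cancel.

The other ingredients have earlier sources. Plane waves on linear flows and
their short wave versions are classical (\cite{cc}, \cite{fv}, \cite{lh}).
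They were iterated formally in \cite{fh}, and cascades of oscillating layers
were used for forced blow up in \cite{cmz}. The way in which one wave
amplifies and orients the next in Proposition 3, including the limiting
equation and the use of a one-sided bound on the pressure Hessian, is due to
\cite{oai} and \cite{abc} (see also \cite{zh}). We need it for an open set of
directions and backgrounds, and we prove that version from an exact reduction
to two scalar equations. No result of those papers is assumed.

\section{Lagrangian Description of Short Waves}

We use $(\nabla u)_{ij}=\partial_ju_i$ and $(v\otimes\xi)y=(\xi\cdot y)v$. The
transpose of $M$ is $M^*$ and its operator norm is $|M|$. Along a particle path
of a smooth solution, the matrix
$$
M[u,a](t)=\nabla u(X(a,t),t)
$$
has trace zero and obeys $\dot M+M^2=-\nabla\nabla p$. We call a
\emph{history} any $C^1$ function $M$ on $[0,1]$, with values in the trace free
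$3\times3$ matrices, for which
$$
K_M=\dot M+M^2
$$
is symmetric. We denote its $C^1$ norm by $\|M\|$. Its deformation $F_M$ solves
$\dot F_M=MF_M$, $F_M(0)={\mathbf I}$, and its vorticity is defined by
$(M-M^*)y=\omega_M\times y$.

A solution of $\dot L=ML$ is a \emph{material vector}, and a solution of
$\dot\xi=-M^*\xi$ is a \emph{material covector}. Their scalar product is
constant. Because $M$ is trace free, the cross product of two material vectors
is a material covector, and that of two material covectors is a material
vector. The symmetry of $K_M$ says that $\omega_M$ is a material vector.

A \emph{wave} on $M$ is a pair $(\xi,v)$ with $\xi\ne0$ that solves
\begin{equation}
\dot\xi=-M^*\xi,\qquad
\dot v=-Mv+2\,\frac{\xi\cdot Mv}{|\xi|^2}\,\xi,\qquad \xi\cdot v=0.
\label{wave}
\end{equation}
The constraint is preserved in time, and $|\dot v|=|Mv|$. Put
$M^+=M+v\otimes\xi$. Differentiation gives
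\begin{equation}
K_{M^+}=K_M+2(\xi\cdot Mv)\,\frac{\xi\otimes\xi}{|\xi|^2}, \label{K}
\end{equation}
so $M^+$ is a history, and
\begin{equation}
F_{M^+}=F_M\left({\mathbf I}+D\otimes\xi(0)\right),\qquad
D(t)=\int_0^tF_M^{-1}v\,ds,\qquad D\cdot\xi(0)=0. \label{F}
\end{equation}
The substitution $(\xi,v)\mapsto(c\xi,v/c)$ with a constant $c>0$ does not
change $M^+$. If $\xi(0)=n$ is a unit vector and $v(0)=b\perp n$, we write
$$
M^+=M\oplus(n,b).
$$
By Gronwall's inequality $M\oplus(n,b)$ is a Lipschitz function of $(M,b)$ on
bounded sets, in the $C^1$ norm and uniformly in $n$. The same is true on every
subinterval $[0,t]$. The matrix $v\otimes\xi$ annihilates $\xi^\perp$ and its
transpose annihilates $\xi$. Therefore parallel waves do not interact:
\begin{equation}
\left(M\oplus(n,b)\right)\oplus(n,b')=M\oplus(n,b+b'). \label{add}
\end{equation}
We attach three numbers to a wave with $v\ne0$:
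\begin{equation}
h=|\xi||v|,\qquad
\kappa=\frac{\xi\cdot Mv}{|\xi||v|},\qquad
\nu=\frac{(\xi\times v)\cdot Mv}{|\xi||v|^2}. \label{hkn}
\end{equation}
The first is the size of the vorticity $\xi\times v$ of the wave. The other two
are the rates at which $M$ turns a line parallel to $v$.

\section{The Two Scalar Formulation}

Let $(\xi,v)$ be a wave on $M$, and let $L\neq0$ be a material vector
perpendicular to $\xi$. We decompose
\begin{equation}
v=\theta\,\frac{L}{|L|^2}+w\,\frac{L\times\xi}{|\xi|^2}. \label{dec}
\end{equation}
Then
\begin{equation}
\dot\theta=-J\,\frac{|L|^2}{|\xi|^2}\,w,\qquad
\dot w=(\xi\cdot\Gamma)\,\theta, \label{two}
\end{equation}
where
$$
J=\omega_M\cdot\xi={\rm const},\qquad
\Gamma=\frac{2\,L\times\dot L}{|L|^4}.
$$
Indeed, $\theta=v\cdot L$, so
$\dot\theta=v\cdot(M-M^*)L=\omega_M\cdot(L\times v)$, which is the first
equation. For the second, note that $w=v\cdot m$ with $m=L\times\xi/|L|^2$.
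Since $m\times L=\xi$ is a material covector, $\dot m=Mm+cL$ for a scalar $c$.
Differentiating $m\cdot L=0$ gives $c|L|^2=-L\cdot Mm-m\cdot ML$. Hence
$$
\dot w=v\cdot Mm-m\cdot Mv+c\theta
=\frac{\theta}{|L|^2}(L\cdot Mm-m\cdot ML)+c\theta
=-\frac{2\theta}{|L|^2}\,m\cdot\dot L,
$$
which is the second equation.

We also use the displacement $Y$ produced by the wave, defined by
\begin{equation}
\dot Y=MY+v,\qquad Y(0)=0. \label{Y}
\end{equation}
It is perpendicular to $\xi$, and $\ddot Y-K_MY=\dot v+Mv$ is parallel to
$\xi$. Fix $0<t_*\le1$. On Lipschitz fields that vanish at $t=0$ and are
perpendicular to $\xi$, consider the symmetric form
$$
{\cal I}(Y_1,Y_2)=\int_0^{t_*}
\left(\dot Y_1\cdot\dot Y_2+Y_1\cdot K_MY_2\right)dt .
$$
If $K_M\ge-{\mathbf I}$ on $[0,t_*]$, then the Poincar\'e inequality and an
integration by parts give, for every such field $Y_1$,
\begin{equation}
{\cal I}(Y_1,Y_1)\ge\frac12\int_0^{t_*}|\dot Y_1|^2dt,\qquad
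{\cal I}(Y,Y_1)=\dot Y(t_*)\cdot Y_1(t_*). \label{ind}
\end{equation}
In that case $Y(t_*)=0$ implies $Y\equiv0$ and $v\equiv0$. The linear map
$v(0)\mapsto Y(t_*)$ is therefore a bijection from $\xi(0)^\perp$ to
$\xi(t_*)^\perp$.

\section{Finite time blow up}

We consider initial velocities of the form
\begin{equation}
u_0(x)=\bar u(x)+\sum_k\frac1{|k|}\im\left(z_ke^{ik\cdot x}\right),\qquad
z_k\in{\mathbf C}^3,\quad k\cdot z_k=0,\quad \sum_k|z_k|<\infty. \label{data}
\end{equation}
Here $\bar u\in H^7$ is divergence free and has mean zero. The sum contains one
vector from each pair $\pm k$ of nonzero integer vectors; the choice is
immaterial in what follows. The mode $k$ has mean square velocity
$|z_k|^2/(2|k|^2)$ and helicity density
$k\cdot(\re z_k\times\im z_k)/|k|^2$.

We use two known results. The first is local existence. The field $u_0$ belongs
to the Besov space $B^1_{\infty,1}\subset C^1$. There is a unique maximal
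solution in $C([0,T_*);B^1_{\infty,1})$ with $T_*>0$, and
$\int_0^{T_*}\|\nabla u\|_{L^\infty}dt=\infty$ if $T_*$ is finite (\cite{pp};
\cite{bcd}, Chapter 7).

The second is weak-strong stability (\cite{li}, \cite{wi}). A weak solution
$u$ is \emph{admissible} if it is weakly continuous in $L^2$ and
$\|u(t)\|_{L^2}\le\|u(0)\|_{L^2}$. Classical solutions are admissible. If $u$
is admissible and $U$ is a $C^1$ solution, then
\begin{equation}
\|u(t)-U(t)\|_{L^2}\le\|u(0)-U(0)\|_{L^2}\,
\exp\int_0^t\|\nabla U\|_{L^\infty}ds. \label{ws}
\end{equation}

We say that $u_0$ \emph{blows up before time} $T$ if $T_*<T$ and, in addition,
every admissible weak solution on $[0,T]$ with datum $u_0$ satisfies
$$
\int_0^T\|\omega(t)\|_{L^\infty}\,dt=\infty .
$$

\begin{thm}
Let $T,R,\delta>0$. There exist numbers $\sigma_k>0$ with
$\sum_k\sigma_k<\infty$ that have the following property. Let
$z_k=\sigma_kg_k$, where the $g_k$ are independent standard complex Gaussian
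vectors in the complexified planes $k^\perp$. Then, with probability at least
$1-\delta$, the datum (\ref{data}) blows up before time $T$ for every $\bar u$
with $\|\bar u\|_{H^7}\le R$.
\end{thm}

In this theorem $\sum|z_k|<\infty$ almost surely. For $\bar u=0$ the law of
$u_0$ is centered, Gaussian and invariant under translations.

\begin{thm}
Let $T,R>0$ and $0<\gamma\le\frac12$. There exist numbers $c_k\ge0$ with
$\sum_kc_k<\infty$ such that every datum (\ref{data}) with
$$
\|\bar u\|_{H^7}\le R,\qquad |z_k|\le c_k,\qquad
|\re z_k\times\im z_k|\ge\gamma c_k^2\quad\mbox{for all }k
$$
blows up before time $T$.
\end{thm}

These hypotheses are unchanged if each $z_k$ is multiplied by an arbitrary
factor $e^{i\varphi_k}$.

The proofs rest on three propositions. The first two show that the operation
$\oplus$ is realized at suitable particles of exact solutions. The third
concerns histories only. Let ${\cal S}(R)$ be the set of solutions of
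(\ref{e}) on $[0,1]$ with $\sup_t\|u(t)\|_{H^7}\le R$.

\begin{prop}
For every $R$ there is a constant $C_R$ with the following property. Let
$u\in{\cal S}(R)$, let $k\in{\mathbf Z}^3$ with $|k|\ge C_R$, and let
$k\cdot z=0$, $|z|\le R$. Then the solution $\tilde u$ with datum
$u(x,0)+|k|^{-1}\im(ze^{ik\cdot x})$ belongs to ${\cal S}(R')$, where $R'$
depends only on $R$ and $|k|$. For every label $a$ and every angle $\varphi$
there is a label $a'$ such that
$$
\left\|M[\tilde u,a']-M[u,a]\oplus
\left(\frac k{|k|},\re(ze^{i\varphi})\right)\right\|\le C_R|k|^{-1/2}.
$$
\end{prop}

\noindent{\bf Proof of Proposition 1.} Constants depend only on $R$. Put
$\mu=|k|$. Let $A$ and $D_t=\partial_t+u\cdot\nabla$ be those of $u$, and set
$$
\Phi=k\cdot A,\qquad \xi=\mu^{-1}\nabla\Phi .
$$
Then $e^{i\Phi}$ is periodic, $D_t\Phi=0$, and $\xi$ is a material covector
along every path. Let $V(x,t)$ be the complex solution of
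$$
D_tV=-(\nabla u)V+Q\xi,\qquad Q=2\,\frac{\xi\cdot(\nabla u)V}{|\xi|^2},
\qquad V(x,0)=z,
$$
and let $G=\xi\times V/|\xi|^2$. We have $\xi\cdot V=0$, and $|\xi|$ is bounded
below. Since $H^7\subset C^5$, the fields $\xi,V,Q,G,D_tG$ are bounded in
$C^4$. Define
$$
\psi=\mu^{-2}\,\nabla\times\re(Ge^{i\Phi})
=\mu^{-1}\im(Ve^{i\Phi})+\mu^{-2}\re\left((\nabla\times G)e^{i\Phi}\right),
$$
$$
q=\mu^{-2}\re(Qe^{i\Phi}).
$$
The field $U=u+\psi$ is divergence free. It has the same initial value as
$\tilde u$, because $G$ is constant at $t=0$. The pair $(U,p+q)$ solves
(\ref{e}) with the force
$$
f=D_t\psi+\psi\cdot\nabla u+\nabla q+\psi\cdot\nabla\psi .
$$
The contributions of order $\mu^{-1}$ to the first three terms cancel by the
equation for $V$. The last term has none, because $\xi\cdot V=0$. Thus $\mu^2f$
is a combination of the functions $e^{il\Phi}$, $|l|\le2$, with coefficients
bounded in $C^2$. In terms of the norm
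$$
\|g\|_*=\mu\|g\|_{L^6}+\|\nabla g\|_{L^6}+\mu^{-1}\|\nabla^2g\|_{L^6}
$$
we obtain $\|f\|_*\le C/\mu$. Also $\|\nabla^jU\|_{L^\infty}\le C\mu^{j-1}$ for
$j=1,2,3$. The Sobolev inequality on balls of radius $1/\mu$ gives
\begin{equation}
\mu\|g\|_{L^\infty}+\|\nabla g\|_{L^\infty}\le C\mu^{1/2}\|g\|_*. \label{sob}
\end{equation}

The differences $r=\tilde u-U$ and $\varpi=\tilde p-p-q$ obey $r(0)=0$ and
$$
\partial_tr+\tilde u\cdot\nabla r+r\cdot\nabla U+\nabla\varpi=-f,
$$
$$
-\Delta\varpi=\nabla\cdot(2r\cdot\nabla U+r\cdot\nabla r+f)
={\rm tr}\left(2\nabla U\nabla r+(\nabla r)^2\right)+\nabla\cdot f .
$$
Suppose that $\|\nabla r\|_{L^\infty}\le1$ up to some time. We apply the
Calder\'on-Zygmund inequality, using the first expression for $\nabla\varpi$
and the second for $\nabla^2\varpi$ and $\nabla^3\varpi$. This yields
$$
\|\nabla\varpi\|_*\le C(\|r\|_*+\|f\|_*).
$$
Next we differentiate the equation for $r$ up to two times. Transport by
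$\tilde u$ preserves the $L^6$ norm. Apart from derivatives of $\nabla\varpi$
and $f$, the other terms in the equation for $\nabla^jr$ are bounded pointwise
by $C\sum_{i\le j}\mu^{j-i}|\nabla^ir|$. Therefore
$$
\|r(t)\|_*\le C\int_0^t\left(\|r\|_*+\mu^{-1}\right)ds .
$$
Gronwall's inequality and (\ref{sob}) give
\begin{equation}
\mu\|r\|_{L^\infty}+\|\nabla r\|_{L^\infty}
+\|\nabla^2\varpi\|_{L^\infty}\le C\mu^{-1/2}. \label{rem}
\end{equation}
For large $\mu$ this improves the assumed bound. So (\ref{rem}) holds, and
$\nabla\tilde u$ is bounded, for as long as $\tilde u$ exists in $[0,1]$. The
standard inequality
$\frac d{dt}\|\tilde u\|_{H^7}\le
C\|\nabla\tilde u\|_{L^\infty}\|\tilde u\|_{H^7}$
now shows that $\tilde u\in{\cal S}(R')$.

Choose $a'$ with $|a'-a|\le\pi/\mu$ and $k\cdot a'=\varphi$ modulo $2\pi$. The
path $\tilde X(a',t)$ of $\tilde u$ stays within $C/\mu$ of $X(a,t)$. The phase
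is almost constant on it:
$$
\frac d{dt}\Phi(\tilde X(a',t),t)=\mu\,\xi\cdot(\psi+r)=O(\mu^{-1/2}).
$$
Hence, with the left sides evaluated at $\tilde X(a',t)$ and the right sides at
$X(a,t)$,
\begin{align*}
\nabla\tilde u&=\nabla u+\re(Ve^{i\varphi})\otimes\xi+O(\mu^{-1/2}),\\
-\nabla\nabla\tilde p&=-\nabla\nabla p
+\re(Qe^{i\varphi})\,\xi\otimes\xi+O(\mu^{-1/2}).
\end{align*}
The first line is the required estimate in $C^0$. The second line, (\ref{K})
and $\dot M=K_M-M^2$ give the estimate of the time derivative. Proposition 1 is
proved.

\medskip
As $\varphi$ varies, $\re(ze^{i\varphi})$ describes an ellipse. Its minor
semi-axis $s(z)=\min_\varphi|\re(ze^{i\varphi})|$ satisfies
\begin{equation}
|z|\,s(z)\ge|\re z\times\im z|. \label{s}
\end{equation}
Let ${\cal N}$ be a finite set of rational directions, that is, of unit vectors
parallel to integer vectors. A \emph{block} of type $({\cal N},W,m)$ is a set
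of integer vectors of distinct lengths, consisting of $m$ positive multiples of
each $n\in{\cal N}$, together with a weight $W>0$. Fix $\gamma>0$. We call
coefficients $z_k$ on the block \emph{regular} if
\begin{equation}
|z_k|\le Wm^{-1/2}\ \mbox{ for all }k,\qquad
\sum_{k/|k|=n}s(z_k)\ge\gamma W\ \mbox{ for all }n\in{\cal N}. \label{reg}
\end{equation}

\begin{prop}
Let ${\cal N}$ and $R,W,\varepsilon>0$ be given. For every sufficiently large
$m$ there exist a block of type $({\cal N},W,m)$, whose vectors can be taken as
long as we wish, and a number $R'$ with the following property. Let
$u\in{\cal S}(R)$, and add to its datum the modes of the block with any regular
coefficients. Then the new solution $\tilde u$ belongs to ${\cal S}(R')$. For
every label $a$, every $n\in{\cal N}$ and every $b\perp n$ with
$|b|\le\gamma W$, there is a label $a'$ such that
$$
\|M[\tilde u,a']-M[u,a]\oplus(n,b)\|\le\varepsilon .
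$$
\end{prop}

\noindent{\bf Proof of Proposition 2.} Write $b=|b|b_0$ with a unit vector
$b_0\perp n$. The ellipse of each mode in the direction $n$ contains two points
$\pm r_kb_0$ with $s(z_k)\le r_k\le|z_k|$. If we change the signs in
$\sum\pm r_k$ one at a time from minus to plus, the sum goes from at most
$-\gamma W$ to at least $\gamma W$, in steps of size at most $2Wm^{-1/2}$. So
there are angles $\varphi_k$ with
$$
\Bigl|\sum_{k/|k|=n}\re(z_ke^{i\varphi_k})-b\Bigr|\le Wm^{-1/2}.
$$
We do the same in the other directions, with $0$ in place of $b$. The lengths
of the wave vectors play no role in this choice.

Order the modes direction by direction, and apply the operations
$\oplus(k/|k|,\re(z_ke^{i\varphi_k}))$ to $M[u,a]$ in that order. By
(\ref{add}) they combine into one operation for each direction. The norm of
$M[u,a]$ is bounded in terms of $R$. By continuity, the outcome is within
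$\varepsilon/2$ of $M[u,a]\oplus(n,b)$ once $m$ is large in terms of
${\cal N},R,W,\gamma,\varepsilon$.

Fix such an $m$. The number of operations and their amplitudes are now bounded.
So there is $\varepsilon'>0$ such that an error of size $\varepsilon'$ after
each operation changes the outcome by at most $\varepsilon/2$. Choose the wave
vectors one at a time, each so long that Proposition 1 applies with an error
less than $\varepsilon'$. Each choice depends on the $H^7$ bound that results
from the previous choices, and not on $u$, $a$, $n$, $b$ or the coefficients.
This proves Proposition 2.

\medskip
We now define the histories that we want to reach. Let $N_0$ be a large
absolute constant, and put
$$
N_{j+1}=N_j^{20},\qquad \ell_j=(\log N_j)^2 .
$$
Then $\ell_{j+1}=400\ell_j$. For fixed $j$ we abbreviate $N=N_j$, $H=N_{j+1}$
and $\ell=\ell_j$. A history has \emph{level} $j$ if it equals
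$B+v\otimes\xi$, where $(\xi,v)$ is a wave on a history $B$, and there is a time
$t_*\in[\frac18,\frac12-\frac1N]$ with the following properties. On the
interval $I=[0,t_*+N^{-3}]$,
\begin{equation}
|B|,\ |\dot B|,\ |F_B|,\ |F_B^{-1}|\le N^2,\qquad
K_B\ge-\left(1-\frac1N\right){\mathbf I}, \label{la}
\end{equation}
\begin{equation}
h\le NH,\qquad \xi\cdot Bv\ge-\frac1{4N}, \label{lb}
\end{equation}
and at the time $t_*$,
\begin{equation}
\frac H2\le h\le2H,\qquad \frac1\ell\le\kappa\le\ell,\qquad
\frac1{2\ell^2}\le\frac\nu\kappa\le\frac2{\ell^2}. \label{lc}
\end{equation}
The numbers $h,\kappa,\nu$ are those of (\ref{hkn}) for the wave on $B$.

Let ${\cal N}_j$ be a set of at most $CH^{12}$ rational directions that comes
within $H^{-6}$ of every unit vector.

\begin{prop}
If $N_0$ is sufficiently large, there are numbers $0<\varepsilon_j<1$ with the
following property. If a history $M$ is within $\varepsilon_j$ of a history of
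level $j$, then there exist $n\in{\cal N}_j$ and $b\perp n$ such that
$$
|b|\le e^{-\ell_j/5}
$$
and $M\oplus(n,b)$ has level $j+1$.
\end{prop}

The amplitude is smaller than any power of $H$, while the number of directions
is a power of $H$. This is why all of them can be put into the data.

\medskip
\noindent{\bf Proof of Proposition 3.} We first assume that
$M=B+v_1\otimes\xi_1$ has level $j$ exactly. Constants $C$ are absolute, and
$o(1)$ tends to zero as $N_0\to\infty$, uniformly in $j$. The letters
$h,\kappa,\nu$ denote the values for $(\xi_1,v_1)$ at $t_*$. We normalize
$|\xi_1(t_*)|=1$ and put
$$
E_1=\xi_1(t_*),\quad E_2=v_1(t_*)/h,\quad E_3=E_1\times E_2,\quad
\beta=\nu/\kappa,\quad \lambda=\sqrt{h\kappa}.
$$
From (\ref{wave}), (\ref{K}), (\ref{F}), (\ref{la}) and (\ref{lb}) we have, on
$I$,
\begin{equation}
|M|,\ |\dot M|,\ |F_M|,\ |F_M^{-1}|\le2N^7H\le\frac{H^2}2,\qquad
K_M\ge-\left(1-\frac1{2N}\right){\mathbf I}. \label{M}
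\end{equation}

\emph{The direction.} Choose $n\in{\cal N}_j$ within $H^{-6}$ of the direction
of $F_M(t_*)^*E_3$. Let $\xi$ be the material covector of $M$ with
$\xi(0)=|F_M(t_*)^*E_3|\,n$. By (\ref{M}),
$$
|\xi(t_*)-E_3|\le H^{-2}.
$$
We use the time $\tau=\lambda(t-t_*)$, denote $\tau$ derivatives by primes, and
work in the window
$$
-1\le\tau\le\tau_1+1,\qquad \tau_1=\ell_{j+1}\beta^{-1/2}\le C\ell^2 .
$$
There $|t-t_*|\le C\ell^3N^{-10}$, so the window lies in $I$. We write
$f\approx g$ if $|f-g|\le C\ell^CN^{-6}$.

Let $\eta$ be the material covector of $B$ with $\eta(t_*)=\xi(t_*)$, and let
$L=\eta\times\xi_1$. Then $L$ is a material vector of $B$. It is also one of
$M$, because $\xi_1\cdot L=0$. By (\ref{la}), in the window,
\begin{equation}
\xi_1-E_1,\quad \frac{v_1}h-E_2,\quad L-E_2,\quad \eta-E_3,\quad B-B(t_*)
\quad\mbox{are }O(\ell^3N^{-8}). \label{frozen}
\end{equation}
Since $\dot L=BL$, it follows that $\Gamma\approx2(\nu E_1-\kappa E_3)$.

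Let $\theta_1,w_1$ be the components (\ref{dec}) of the wave $(\xi_1,v_1)$. The
equation for $\xi$ gives
\begin{equation}
\xi=\eta+P\xi_1,\qquad
\dot P=-\eta\cdot v_1=\frac{|L|^2}{|\xi_1|^2}\,w_1,\qquad P(t_*)=0. \label{P}
\end{equation}
We have $\theta_1/h\approx1$ and $w_1(t_*)=O(H^{-1})$. The second equation in
(\ref{two}) gives $(w_1/\lambda)'\approx2\beta$. With
$$
P_0=\beta\tau^2,\qquad \rho=\sqrt{1+P_0^2},
$$
we conclude that
\begin{equation}
P\approx P_0,\qquad P'\approx\frac{w_1}\lambda\approx P_0',\qquad
|\xi|\approx\rho,\qquad \xi\cdot\Gamma\approx-2\kappa(1-\beta P_0).
\label{approx}
\end{equation}
In the window $\rho\le C\ell^2$ and $|\rho'|\le|P_0'|\le C$. Finally, we
evaluate the constant $J=(\omega_B+\xi_1\times v_1)\cdot\xi$ at $t_*$ and find
$J/h\approx1$.

\emph{The polarization.} The vectors $f_2=L/|L|$ and $f_1=f_2\times\xi/|\xi|$
form an orthonormal basis of $\xi^\perp$. By Section 3 and (\ref{M}), there is a
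unique wave $(\xi,v)$ on $M$ whose displacement satisfies $Y(t_*)=-f_1(t_*)$.

Consider the test fields $Y_i=(1+\tau)f_i$ for $-1\le\tau\le0$, extended by
zero to earlier times. On their support $|\dot f_i|\le C\lambda$ by (\ref{P})
and (\ref{approx}), and $|K_M|\le C\lambda^2$ by (\ref{K}) and (\ref{frozen}).
Thus ${\cal I}(Y_i,Y_i)\le C\lambda$. By (\ref{ind}) we have
${\cal I}(Y,Y)=-{\cal I}(Y,Y_1)$. The Schwarz inequality for ${\cal I}$ then
gives, at $t_*$,
$$
0\le-\dot Y\cdot f_1={\cal I}(Y,Y)\le C\lambda,\qquad
|\dot Y\cdot f_2|\le C\lambda .
$$
At that time $v=\dot Y+Mf_1$ and $Mf_1=hf_2+O(N^2)$. So the components
(\ref{dec}) of $v$ satisfy
\begin{equation}
\theta(t_*)=h+O(\lambda),\qquad -C\lambda\le w(t_*)\le CN^2. \label{start}
\end{equation}

The same estimate controls the wave before $t_*$. By (\ref{ind}), (\ref{Y}) and
(\ref{M}), $\int_0^{t_*}|v|^2dt\le CH^4\lambda$. Since $|\dot v|\le H^2|v|$ and
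$\lambda\le H$, we get $|v|^2\le|v(t_*)|^2+CH^7\le H^8$ on $[0,t_*]$. Also
$|\xi|\le H^4$ there. Denote by $h^+,\kappa^+,\nu^+$ the functions (\ref{hkn})
of the new wave on $M$. As $h^+(t_*)\ge1$, we have shown that
\begin{equation}
h^+(t)\le H^8h^+(t_*)\qquad\mbox{for }0\le t\le t_*. \label{past}
\end{equation}

\emph{The growth.} For $\tau\ge0$, and as long as $\theta>0$, set
$$
\chi=-\frac{Jw}{\lambda\rho\theta},\qquad Z=\chi+\frac{\rho'}2 .
$$
By (\ref{two}) and (\ref{approx}) there are functions $\alpha_1\approx0$ and
$\alpha_2\approx0$ such that
$$
\frac{\theta'}\theta=(1+\alpha_1)\frac\chi\rho,\qquad
\rho\chi'=2-2\beta P_0+\alpha_2-(1+\alpha_1)\chi^2-\rho'\chi .
$$
The relations $(P_0')^2=4\beta P_0$ and $P_0''=2\beta$ imply
\begin{equation}
\frac{(\rho')^2}4=\beta P_0-\frac{\beta P_0}{\rho^2},\qquad
\frac{\rho\rho''}2+\frac{(\rho')^2}4=2\beta P_0+\frac{\beta P_0}{\rho^2}.
\label{rho}
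\end{equation}
Therefore
\begin{equation}
\rho Z'=2-Z^2+\left[\frac{\beta P_0}{\rho^2}+\alpha_2-\alpha_1\chi^2\right].
\label{ric}
\end{equation}
By (\ref{start}), $Z$ starts in an interval $[-1,C_0]$ with an absolute
$C_0\ge2$. While it is there, $|\chi|\le C$ and the bracket in (\ref{ric}) is
$O(\beta)$. The right side of (\ref{ric}) is then positive at $Z=-1$ and
negative at $Z=C_0$. Hence $Z$ stays in $[-1,C_0]$, and $\theta$ stays
positive, for $0\le\tau\le\tau_1+1$.

We have $\rho Z'\ge0.9$ when $|Z|\le1$, and $\rho\le1.1$ on $[0,3]$. So $Z\ge1$
for $\tau\ge3$. Put $\tau_0=\frac12\beta^{-1/2}$. Then
\begin{equation}
\int_{\tau_0}^{2\tau_0}\frac{d\tau}\rho\ge\frac{\tau_0}{\sqrt2}\ge\frac\ell4 .
\label{long}
\end{equation}
Writing $2-Z^2=-(Z+\sqrt2)(Z-\sqrt2)$ in (\ref{ric}) and using (\ref{long}), we
obtain
\begin{equation}
Z(\tau_1)=\sqrt2+o(1). \label{Z}
\end{equation}

Because $w/\theta=-\lambda\rho\chi/J=O(\ell^CN^{-10})$, we have
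\begin{equation}
\frac v\theta=E_2+O(\ell^CN^{-8}),\qquad \xi=E_3+PE_1+O(\ell^CN^{-8}).
\label{vxi}
\end{equation}
In particular $h^+$ is within a factor two of $\rho\theta$. Moreover
$(\log(\sqrt\rho\,\theta))'\approx Z/\rho$, and $\rho$ is increasing. Let
$t^+=t_*+\tau_1/\lambda$. The bounds on $Z$ and (\ref{long}) give
$$
h^+\le Ch^+(t^+)\ \mbox{ for }0\le\tau\le\tau_1+1,\qquad
h^+\le Ce^{-\ell/4}h^+(t^+)\ \mbox{ for }0\le\tau\le\tau_0 .
$$
We multiply $v$ by a positive constant so that $h^+(t^+)=H^{20}=N_{j+2}$. Using
(\ref{past}) and $CH^{28}e^{-\ell/4}\le e^{-\ell/5}$, we obtain
\begin{equation}
h^+\le e^{-\ell/5}\ \mbox{ on }[0,t_*+\tau_0/\lambda],\qquad
h^+\le CH^{20}\ \mbox{ on }[0,t^++1/\lambda]. \label{size}
\end{equation}
Thus $M+v\otimes\xi=M\oplus(n,b)$ with $|b|=h^+(0)\le e^{-\ell/5}$.

\emph{The new turning rates.} We have $Mv=Bv+(\xi_1\cdot v)v_1$. From
(\ref{dec}) and (\ref{P}) we get the exact formulas
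$$
\xi_1\cdot v=\frac{|L|^2}{|\xi|^2}\,w,\qquad \xi\cdot v_1=-\lambda P',\qquad
(\xi\times v)\cdot v_1=w\theta_1-\theta w_1\frac{\xi\cdot\xi_1}{|\xi_1|^2}.
$$
By (\ref{approx}) and $P_0P_0'=\rho\rho'$, they give
$$
\frac{h}{\lambda\theta}\,\xi_1\cdot v\approx-\frac\chi\rho,\qquad
\frac{\xi\cdot v_1}\lambda\approx-P_0',\qquad
\frac{(\xi\times v)\cdot v_1}{\lambda\theta}\approx-\rho(\chi+\rho').
$$
By (\ref{frozen}), (\ref{vxi}) and $|B|\le N^2$,
$$
\frac{\xi\cdot Bv}\theta\approx\kappa(P_0+\beta),\qquad
\frac{(\xi\times v)\cdot Bv}{\theta^2}\approx\kappa(\beta P_0-1).
$$
We add the two contributions, and use $\lambda^2=h\kappa$ and (\ref{rho}):
\begin{equation}
\kappa^+\approx\frac\kappa\rho\left(P_0+\beta+\frac{P_0'\chi}\rho\right),\qquad
\nu^+\approx\frac\kappa\rho\left(Z^2-1+\frac{\beta P_0}{\rho^2}\right).
\label{new}
\end{equation}
For $\tau\ge\tau_0$ we have $P_0\ge\frac14$, while
$|P_0'\chi|/\rho\le C\sqrt\beta$. Hence $\kappa^+>0$ for
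$\tau_0\le\tau\le\tau_1+1$. At earlier times we use (\ref{size}) and
(\ref{M}). Altogether
\begin{equation}
\xi\cdot Mv\ge-H^2e^{-\ell/5}\ge-\frac1{8H}\qquad\mbox{on }[0,t^++1/\lambda].
\label{sign}
\end{equation}
At $t^+$ we have $P_0=\ell_{j+1}^2$, and (\ref{Z}) and (\ref{new}) give
\begin{equation}
h^+=N_{j+2},\qquad \kappa^+=(1+o(1))\kappa,\qquad
\frac{\nu^+}{\kappa^+}=\frac{1+o(1)}{\ell_{j+1}^2}. \label{end}
\end{equation}

\emph{Conclusion.} We take $M$ as the new background and $t^+$ as the new
distinguished time. It lies in $[\frac18,\frac12-\frac1H]$, and the interval
$I^+=[0,t^++H^{-3}]$ is contained in $I$ and in $[0,t^++1/\lambda]$. At level
$j+1$, condition (\ref{la}) follows from (\ref{M}), condition (\ref{lb}) from
(\ref{size}) and (\ref{sign}), and condition (\ref{lc}) from (\ref{end}). Each
of these inequalities holds with a positive margin that depends only on $j$.

Now replace $M$ by a nearby history, keeping $n$, $b$ and $t^+$. On $I^+$ the
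$C^1$ norm of $M$ is bounded in terms of $j$. With the normalization
$|\xi(0)|=1$, the lengths $|\xi|$ on $I^+$ and $|v(t^+)|$ are bounded above and
below in terms of $j$. So all the quantities in (\ref{la})--(\ref{lc}) change
by at most a constant, depending on $j$, times the $C^1$ distance between the
two histories. This determines $\varepsilon_j$ and proves Proposition 3.

\medskip
\noindent{\bf Proof of Theorems 1 and 2.} If $u$ solves (\ref{e}), so does
$cu(x,ct)$. It is therefore enough to treat $T=1$ and one small absolute value
$R=\epsilon$. We construct a sequence of blocks such that every datum
(\ref{data}) with $\|\bar u\|_{H^7}\le2\epsilon$, with regular coefficients on
all the blocks, and with no other modes, blows up before time $1$. Each block
consists of vectors longer than all the previous ones. Its number $m$ can be
taken as large as we wish when the block is chosen.

We begin with an explicit history of level $0$. In the standard basis let
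$$
b_*=e_1+\ell_0^{-2}e_3,\qquad B=b_*\otimes e_2=0\oplus(e_2,b_*),\qquad
t_*=\frac18 .
$$
Then $K_B=0$. Take the wave on $B$ with $\xi(t_*)=e_1$ and $v(t_*)=N_1e_2$. At
$t_*$ it has $h=N_1$, $\kappa=1$ and $\nu=\ell_0^{-2}$. Since
$|\dot\kappa|\le2|B|^2\le4$ and $|\dot h|\le2|B|h$, we have $\kappa\ge\frac12$
and $h\le2N_1$ on $I$. So $B+v\otimes\xi$ has level $0$. The vector
$\xi(0)=e_1+\frac18e_2$ has a rational direction.

If $\epsilon$ is small, the solution with datum $\bar u$ belongs to
${\cal S}(4\epsilon)$ and its histories have norm at most $C\epsilon$. We apply
Proposition 2 twice, first with the single direction $e_2$ and then with the
single direction of $\xi(0)$, with weights large enough for the two amplitudes.
If $\epsilon$ and the two tolerances are small, the continuity of $\oplus$
gives the case $j=0$ of the following statement.

\begin{quote}
For all permitted $\bar u$ and all regular coefficients on the blocks chosen so
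far, the solution $u^j$ belongs to ${\cal S}(R_j)$, and one of its histories is
within $\varepsilon_j$ of a history of level $j$.
\end{quote}

Suppose that this holds for $j$, with $R_j\ge j+1$. We apply Proposition 2 with
$$
{\cal N}={\cal N}_j,\qquad R=R_j,\qquad W=W_j=\gamma^{-1}e^{-\ell_j/5},\qquad
\varepsilon=\varepsilon_{j+1}.
$$
For each solution $u^j$, Proposition 3 provides a pair $(n,b)$, and Proposition
2 then provides a label at which the statement holds for $j+1$. The pair and
the label depend on the solution, but the block does not.

By (\ref{reg}), the contribution of a block to the $L^2$ norm of the datum is as
small as we like if its vectors are long enough. At each step we can therefore
impose finitely many further lower bounds on the lengths, so that the full
datum satisfies
\begin{equation}
\|u_0-u^j(0)\|_{L^2}\le R_j^{-3}e^{-C_1R_j}\qquad\mbox{for all }j.
\label{tail}
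\end{equation}
Here $C_1$ is the constant in $\|\nabla u\|_{L^\infty}\le C_1\|u\|_{H^7}$.

Let $u$ be an admissible weak solution on $[0,\frac12]$ with datum $u_0$. By
(\ref{ws}) and (\ref{tail}),
\begin{equation}
\|u(t)-u^j(t)\|_{L^2}\le R_j^{-3}. \label{close}
\end{equation}
Let $\omega^j$ be the vorticity of $u^j$, and let $\phi_j$ be a standard
mollifier at scale $1/R_j$. Then $|\phi_j*\omega^j-\omega^j|\le C$, and
(\ref{close}) gives $|\phi_j*(\omega-\omega^j)|\le CR_j^{5/2}R_j^{-3}$. Thus
$$
\|\omega(t)\|_{L^\infty}\ge\|\omega^j(t)\|_{L^\infty}-C .
$$
In a history of level $j$ we have $|\dot h|\le2N_j^2h$ and
$|\omega_B|\le2N_j^2$ on $I$. It follows that
$\|\omega^j(t)\|_{L^\infty}\ge\frac14N_j^{20}$ on an interval
$[t_*,t_*+N_j^{-3}]\subset[0,\frac12]$. Since $j$ is arbitrary,
$$
\int_0^{1/2}\|\omega(t)\|_{L^\infty}\,dt=\infty .
$$
This is impossible for a classical solution on $[0,\frac12]$, so
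$T_*\le\frac12$. Hence $u_0$ blows up before time $1$.

Define $c_k=W/m$ on each block, with the $W$ and $m$ of that block, and $c_k=0$
off the blocks. Apart from the two initial blocks, the sum of the $c_k$ is
$$
\sum_j|{\cal N}_j|\,W_j\le\frac C\gamma\sum_jN_j^{240}e^{-(\log N_j)^2/5}
<\infty .
$$
Under the hypotheses of Theorem 2, (\ref{s}) gives $s(z_k)\ge\gamma c_k$. So
the coefficients are regular, and Theorem 2 follows.

For Theorem 1 take $\gamma=\frac12{\mathbf E}\,s(g_k)$, which is positive and
independent of $k$, and put $\sigma_k=c_k$ on the blocks. Conditions
(\ref{reg}) become
$$
|g_k|\le\sqrt m,\qquad \frac1m\sum_{k/|k|=n}s(g_k)\ge\gamma .
$$
For a fixed set of directions their probability does not depend on the lengths
of the vectors. It tends to one as $m\to\infty$, by the Gaussian tail bound and
the law of large numbers. We choose the numbers $m$ so that the probabilities
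of failure add up to at most $\delta/2$.

Off the blocks put $\sigma_k=\sigma e^{-|k|}$. If $\sigma>0$ is small, the sum
of these modes has $H^7$ norm at most $\epsilon$ with probability at least
$1-\delta/2$, and we absorb it in $\bar u$. On the intersection of the two
events the construction applies to every $\bar u$ with
$\|\bar u\|_{H^7}\le\epsilon$. This proves Theorem 1.

\section{The stability issue}

The instability of a particular singularity does not make singularities
unlikely. The cascade in Proposition 3 requires a wave with a very precise
direction and polarization, and we do not claim that it persists at the same
particle when the data are changed. What we have shown is that, after any
change of the phases and any smooth perturbation of the permitted size, a
cascade takes place at some particle. In particular, there can be no theorem
of almost sure global regularity for all homogeneous Gaussian fields in
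$B^1_{\infty,1}$, and randomizing the Fourier phases of a datum in this space
need not prevent blow up.

The singularities found here are mild. In the normalization of the proof,
(\ref{ws}) and (\ref{tail}) show that the $u^j$ converge in $C([0,1];L^2)$.
Their limit is a weak solution that conserves energy, and by (\ref{close}),
which is valid on all of $[0,1]$, it is the only admissible one. We know that
its vorticity is unbounded by time $\frac12$. We do not know whether this
happens already at the first singular time $T_*$.

The paper \cite{c} also conjectures a condition that excludes blow up, namely
smoothness of the calibrator
$$
C^A(x,t;y)=\nabla A(x+y,t)\left(\nabla A(x,t)\right)^{-1}.
$$
For smooth periodic solutions boundedness is already enough. Since $A-x$ is
periodic, the mean of $\nabla A$ is the identity. The Cauchy formula therefore
reads
$$
\omega(x,t)=\left\{\frac1{(2\pi)^3}\int_{{\mathbf T}^3}C^A(x,t;y)\,dy\right\}
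\omega_0(A(x,t)).
$$
Moreover $C^A(x,t;y+y')=C^A(x+y,t;y')\,C^A(x,t;y)$. A uniform bound on $C^A$ for
$y$ in a fixed ball about the origin thus gives a bound for all $y$. It bounds
the vorticity, and the solution continues by \cite{bkm}.

It remains open whether Theorem 1 holds for $C^{1,\mu}$ or smooth Gaussian
fields, or for a power law spectrum. The amplitudes in our construction decay
very rapidly. The regularity is lost in the choice of the frequencies.
Proposition 1 controls the solution at every particle, including those where
the phases combine in the worst way, and each new frequency has to dominate
that worst case. A smoother result would need bounds at those particles that
are comparable to the bounds along the cascade itself.

\begin{thebibliography}{99}

\bibitem{abc} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, Finite-time
singularity formation for the three-dimensional Euler equations,
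arXiv:2611.26772 (2026).

\bibitem{bcd} H. Bahouri, J.-Y. Chemin, R. Danchin, {\em Fourier Analysis and
Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{bat} G. K. Batchelor, {\em The Theory of Homogeneous Turbulence},
Cambridge University Press, 1953.

\bibitem{bkm} J. T. Beale, T. Kato, A. Majda, Remarks on the breakdown of
smooth solutions for the 3-D Euler equations, Comm. Math. Phys. {\bf 94}
(1984), 61--66.

\bibitem{ch} J. Chen, T. Y. Hou, Stable nearly self-similar blowup of the 2D
Boussinesq and 3D Euler equations with smooth data I: Analysis,
arXiv:2210.07191; II: Rigorous numerics, Multiscale Model. Simul. (2025).

\bibitem{c} P. Constantin, An Eulerian-Lagrangian approach for incompressible
fluids: local theory, J. Amer. Math. Soc. {\bf 14} (2001), 263--278;
arXiv:math/0004059.

\bibitem{cmz} D. C\'ordoba, L. Mart\'{\i}nez-Zoroa, Blow-up for the
incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$
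force, arXiv:2309.08495 (2023).

\bibitem{cc} A. D. D. Craik, W. O. Criminale, Evolution of wavelike
disturbances in shear flows: a class of exact solutions of the Navier-Stokes
equations, Proc. Roy. Soc. London A {\bf 406} (1986), 13--26.

\bibitem{el} T. M. Elgindi, Finite-time singularity formation for
$C^{1,\alpha}$ solutions to the incompressible Euler equations on
${\mathbf R}^3$, Ann. of Math. {\bf 194} (2021), 647--727.

\bibitem{egm} T. M. Elgindi, T.-E. Ghoul, N. Masmoudi, On the stability of
self-similar blow-up for $C^{1,\alpha}$ solutions to the incompressible Euler
equations on ${\mathbf R}^3$, Cambridge J. Math. {\bf 9} (2021), 1035--1075.

\bibitem{fh} B. R. Fabijonas, D. D. Holm, Multi-frequency Craik-Criminale
solutions of the Navier-Stokes equations, arXiv:nlin/0304049 (2003).

\bibitem{fv} S. Friedlander, M. M. Vishik, Instability criteria for the flow
of an inviscid incompressible fluid, Phys. Rev. Lett. {\bf 66} (1991),
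2204--2206.

\bibitem{lh} A. Lifschitz, E. Hameiri, Local stability conditions in fluid
dynamics, Phys. Fluids A {\bf 3} (1991), 2644--2651.

\bibitem{li} P.-L. Lions, {\em Mathematical Topics in Fluid Mechanics,
Vol. 1}, Oxford University Press, 1996.

\bibitem{oai} OpenAI, Finite time blowup for the Euler equation, preprint
(2026).

\bibitem{pp} H. C. Pak, Y. J. Park, Existence of solution for the Euler
equations in a critical Besov space $B^1_{\infty,1}({\mathbf R}^n)$, Comm.
Partial Differential Equations {\bf 29} (2004), 1149--1166.

\bibitem{vv} A. F. Vasseur, M. Vishik, Blow-up solutions to 3D Euler are
hydrodynamically unstable, Comm. Math. Phys. {\bf 378} (2020), 557--568.

\bibitem{wi} E. Wiedemann, Weak-strong uniqueness in fluid dynamics,
arXiv:1705.04220 (2017).

\bibitem{y} C. Yang, Finite-time blow-up with bounded vorticity for the
three-dimensional incompressible Euler equations, arXiv:2612.32830 (2026).

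\bibitem{zh} F. Zheng, Finite-time blowup of the Euler equation without
forcing, arXiv:2610.02509 (2026).

\bibitem{zyg} A. Zygmund, {\em Trigonometric Series}, 2nd ed., Cambridge
University Press, 1959.

\end{thebibliography}
\end{document}
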